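\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\def\e{\varepsilon}\def\p{\partial}\def\la{\langle}\def\ra{\rangle}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cQ{\mathcal Q}
\def\be{\mathbf e}\def\dd{\mathsf d}\def\qed{\hfill$\Box$}

\title{The Landau--Lifshitz limit\\ of the quantum Heisenberg ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Landau--Lifshitz equation from the Schr\"odinger dynamics of the nearest-neighbour Heisenberg ferromagnet, at fixed spin and in every dimension. While the limit is smooth we obtain a rate of convergence and, in dimension at most three, Gaussian fluctuations. For arbitrary times we obtain weak solutions. Bounded samples with dipolar forces are treated as well.
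\end{abstract}

\section{Introduction}

We consider quantum spins on the lattice $\Lambda=\e\Z^d/\Z^d\subset\T^d$, where $1/\e\geq3$ is an integer. Each site carries a spin operator $S_x$ of fixed size $s\in\{\frac12,1,\frac32,\dots\}$, and $\sigma_x=S_x/s$. An edge is a pair $e=(x,y)$ with $y=x+\e\be_j$ for some $1\le j\le d$. The wave function $\Psi(t)\in\bigotimes_x\C^{2s+1}$ solves
\begin{equation}\label{S}
i\hbar\,\p_t\Psi=H\Psi,\qquad \hbar=\e^d/s,
\end{equation}
\begin{equation}\label{H}
H=\e^{d-2}\sum_e(1-\sigma_x\cdot\sigma_y)-\frac{\e^d}{2d}\sum_e\sigma_x\cdot A\sigma_y-\e^d\sum_xB(x)\cdot\sigma_x .
\end{equation}
The anisotropy $A$ is a real symmetric matrix and the applied field $B:\T^d\to\R^3$ is smooth. When $A$ and $B$ vanish, \eqref{S} is simply the evolution generated by $\sum_e(s^2-S_x\cdot S_y)$, observed at the time $t/(s\e^2)$. Our subject is the limit $\e\to0$.

The expected limit can be read on the Heisenberg equation
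\begin{equation}\label{Heis}
\frac i\hbar[H,\sigma_x]=\sigma_x\times\Big(\sum_{y\sim x}\Big(\frac1{\e^2}+\frac A{2d}\Big)\sigma_y+B(x)\Big).
\end{equation}
Write $\la X\ra_t=\la\Psi(t),X\Psi(t)\ra$. If neighbouring spins were uncorrelated and $\la\sigma_x\ra_t=m(t,x)$ with $m$ smooth, we would find the Landau--Lifshitz equation \cite{LL}
\begin{equation}\label{LL}
\p_tm=m\times(\Delta m+Am+B),\qquad |m|=1,
\end{equation}
whose energy is $\cE(m)=\int\frac12|\nabla m|^2-\frac12m\cdot Am-B\cdot m$. However, the dynamics creates correlations, and in \eqref{Heis} they are multiplied by $\e^{-2}$. A single spin is not close to being classical, and it has only $2d$ neighbours over which to average.

The continuum description of the ferromagnet goes back to \cite{LL} and \cite{HK}. It is used for spin $\frac12$ in the study of spin chains, on the basis of formal arguments and numerical evidence, see \cite{Kr}, \cite{MPP}. The rigorous derivations known to us remove one of the two difficulties above. Sulem, Sulem and Bardos \cite{SSB} start from classical spins. Fr\"ohlich, Knowles and Lenzmann \cite{FKL} obtain classical spin dynamics either as $s\to\infty$ or for interactions of macroscopic range; see also \cite{MPS} for a limit of mean-field type. At fixed spin, Correggi, Giuliani and Seiringer \cite{CGS} justified spin-wave theory for the free energy, which is a static quantity. For other quantum systems with fixed short-range forces, the hydrodynamic limit of Nachtergaele and Yau \cite{NY} rests on an ergodicity assumption. We know of no earlier derivation of \eqref{LL} from \eqref{S} at fixed $s$.

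Our first result is such a derivation. For $u,v:\Lambda\to\R^3$ we set
$$(u,v)=\e^d\sum_xu_x\cdot v_x,\qquad \|v\|^2=(v,v),\qquad \|v\|_1^2=\|v\|^2+\e^{d-2}\sum_e|v_y-v_x|^2,$$
and $\|\cdot\|_{-1}$ is the norm dual to $\|\cdot\|_1$. For $\omega\in\mathbb S^2$, let $|\omega\ra$ be a unit vector with $\omega\cdot\sigma|\omega\ra=|\omega\ra$. To $m:\Lambda\to\mathbb S^2$ we associate the product state $\Psi_m=\bigotimes_x|m_x\ra$. Finally,
\begin{equation}\label{r}
r_\e=\e\ \ \text{if } d=1,\qquad r_\e=\e^2|\log\e|\ \ \text{if } d=2,\qquad r_\e=\e^2\ \ \text{if } d\geq3 .
\end{equation}

\begin{theo}\label{main}
Let $d$ and $s$ be arbitrary, and let $m$ be a smooth solution of \eqref{LL} on $[0,T]\times\T^d$ with initial value $m_0$. For a normalized solution of \eqref{S}, set
$$\alpha=\big|\la H\ra_0-\la\Psi_{m_0},H\Psi_{m_0}\ra\big|+\big\|\la\sigma\ra_0-m_0\big\| .$$
There is a constant $C$, independent of $\e$ and of the solution of \eqref{S}, such that for $0\le t\le T$
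\begin{equation}\label{conv}
\e^d\sum_x\big\la1-m(t,x)\cdot\sigma_x\big\ra_t+\big\|\la\sigma\ra_t-m(t)\big\|_1^2\le C(\alpha+r_\e).
\end{equation}
\end{theo}

Since $\la\Psi_{m_0},H\Psi_{m_0}\ra\to\cE(m_0)$, the condition $\alpha\to0$ only asks that the initial magnetization and energy converge. The initial state may be entangled, and $\alpha=0$ for the product state. The first term in \eqref{conv} controls the fraction of spins that are not in the state $|m(t,x)\ra$, so the local quantum state is determined too. This is a zero-temperature result: the microscopic energy per site is $O(\e^2)$, and no damping appears.

The proof adapts the idea by which Chiron and Rousset \cite{CR} justified supercritical geometric optics for nonlinear Schr\"odinger equations. They stay with the original equation and measure the deviation $w$ from an approximate solution by the Hessian of the modulated energy plus $K\e^2\|w\|_{L^2}^2$. This quantity grows at a rate independent of $\e$. A singular term without sign is kept inside the functional, and positivity is restored by taking $K$ large. We use the same functional with the \emph{operator} $w_x=\sigma_x-m(t,x)$. The term without sign now describes the creation of pairs of excitations on neighbouring sites. Lemma \ref{key}, which controls it, is the main estimate of the paper.

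Several other ideas are borrowed. For classical spins the functional is the $H^1$ distance used in weak--strong uniqueness arguments such as \cite{DS}, and parallel transport was used to compare Schr\"odinger maps in \cite{McG}. Gronwall estimates for an excitation energy plus a number of excitations are familiar for Bose gases \cite{BOS}, \cite{BS}. Spreading a two-point function along a lattice flow is the method of Jara and Menezes \cite{JM} for exclusion processes, where the rates \eqref{r} and the threshold $d\le3$ for fluctuations already occur.

We then extend Theorem \ref{main} in three directions. Theorem \ref{fluct} shows that for $d\le3$ the quantum fluctuations of the magnetization are Gaussian and follow the linearization of \eqref{LL}. This is spin-wave theory around an arbitrary smooth solution. Next, smooth Schr\"odinger maps exist for short times \cite{DW}, but they can blow up, already in the plane \cite{MRR}. Theorem \ref{global} shows that, for all data of bounded energy and all times, every limit point is a statistical mixture of weak solutions of \eqref{LL}. Lastly, Theorem \ref{sample} deals with a bounded three-dimensional sample and includes the dipolar interaction. The limit is then the undamped equation of micromagnetics, with its stray field and Neumann boundary condition.

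Section \ref{secstab} contains the stability estimate. Theorem \ref{main} and the description of the fluctuations are deduced from it in section \ref{secconv}. Weak solutions are the subject of section \ref{secglobal} and bounded samples that of section \ref{secsample}. The lattice flow is built in the appendix.

\section{Stability of product states}\label{secstab}

We introduce the classical lattice energy
$$E(v)=\frac{\e^{d-2}}2\sum_e|v_y-v_x|^2-\frac{\e^d}{2d}\sum_ev_x\cdot Av_y-(B,v),\qquad v:\Lambda\to\R^3 .$$
For unit fields, $E(m)=\la\Psi_m,H\Psi_m\ra$. Its gradient for $(\cdot,\cdot)$ is
$$E'(v)_x=-\sum_{y\sim x}\Big(\frac{v_y-v_x}{\e^2}+\frac{Av_y}{2d}\Big)-B(x),$$
and its Hessian $E''$ is constant. In this section $m_x(t)\in\mathbb S^2$ and $b_x(t)\in\R^3$ are $C^1$ functions of time forming an approximate solution in the following sense. With $\rho=E'(m)-b$, and for some $\kappa$,
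\begin{equation}\label{app}
\p_tm=b\times m,\qquad |b_x|+\frac{|m_y-m_x|+|b_y-b_x|}\e\le\kappa,\qquad \|\rho\|_{-1}^2+\|\p_t\rho\|_{-1}^2\le\kappa r_\e .
\end{equation}
We set
$$w_x=\sigma_x-m_x,\qquad n_x=1-m_x\cdot\sigma_x=-m_x\cdot w_x\geq0 .$$
For a classical spin, $2n_x$ would be $|w_x|^2$. For each edge, let $R_e$ be a rotation of least angle with $R_em_y=m_x$, so that $|R_e-1|\le\kappa\e$. Define
\begin{equation}\label{ke}
k_e=1-\sigma_x\cdot R_e\sigma_y=n_x+n_y-w_x\cdot R_ew_y\geq0,
\end{equation}
$$\cN=\e^d\sum_xn_x,\qquad \cG=\e^{d-2}\sum_ek_e,\qquad \cM=\cG+\cN+r_\e .$$
The operators $\cG$ and $\cN$ annihilate $\Psi_m$. Our modulated functional is
$$\cF=H-E(m)-(b,w)+K(\cN+r_\e).$$
For a time-dependent operator we write $DX=\p_tX+\frac i\hbar[H,X]$, so that $\frac d{dt}\la X\ra_t=\la DX\ra_t$.

\begin{theo}\label{stab}
Assume \eqref{app}. There exist $K$ and $C$, depending only on $d,s,A,\kappa$, such that
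$$\tfrac12\cM\le\cF\le C\cM,\qquad \pm D\cF\le C\cF .$$
In particular, every solution of \eqref{S} satisfies, for $t\geq0$,
\begin{equation}\label{gron}
\la\cM\ra_t\le2e^{Ct}\la\cF\ra_0\le2Ce^{Ct}\la\cM\ra_0 .
\end{equation}
\end{theo}

\subsection{Proof of Theorem \ref{stab}}

We call \emph{admissible} an operator of the form
\begin{equation}\label{adm}
\cQ(w)=\e^d\sum_e\Big(\frac1\e\,g_e\cdot(w_x\times w_y)+w_x\cdot\Gamma_ew_y\Big),
\end{equation}
where the real vectors $g_e$ and the real matrices $\Gamma_e$ are bounded independently of $\e$. The following lemma is proved in the next subsection.

\begin{lem}\label{key}
Let $\la\cdot\ra$ be the expectation in any unit vector and let $\cQ$ be admissible. Then
\begin{equation}\label{lin}
\|\la w\ra\|_1^2\le C\la\cG+\cN\ra,
\end{equation}
\begin{equation}\label{quad}
|\la\cQ(w)\ra|\le C\la\cM\ra^{1/2}\la\cN+r_\e\ra^{1/2},
\end{equation}
where $C$ depends only on $d,s,\kappa$ and on the bound for the coefficients.
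\end{lem}

\noindent{\bf Positivity.} Expanding $\sigma=m+w$ and using \eqref{ke}, we have on each edge
$$1-\sigma_x\cdot\sigma_y=\tfrac12|m_y-m_x|^2+(m_y-m_x)\cdot(w_y-w_x)+k_e+w_x\cdot(R_e-1)w_y .$$
Therefore
\begin{equation}\label{Fexp}
\cF=\cG+K(\cN+r_\e)+(\rho,w)+\cQ_*(w),\qquad \cQ_*(w)=\e^d\sum_ew_x\cdot\Big(\frac{R_e-1}{\e^2}-\frac A{2d}\Big)w_y .
\end{equation}
The antisymmetric part of $R_e-1$ is $O(\e)$. Its symmetric part is $-\frac12(R_e-1)^T(R_e-1)=O(\e^2)$. Hence $\cQ_*$ is admissible, and Lemma \ref{key} together with \eqref{app} gives
$$\pm\big((\rho,w)+\cQ_*(w)\big)\le\tfrac12\cM+C_0(\cN+r_\e),$$
with $C_0$ independent of $K$. The choice $K=C_0+1$ yields $\frac12\cM\le\cF\le C\cM$.

\medskip\noindent{\bf Time derivative.} For $f:\Lambda\to\R^3$, consider the polynomial
$$\cC_f(v)=(f,E'(v)\times v)=\cQ_f(v)+(f,v\times B),$$
\begin{equation}\label{Qf}
\cQ_f(v)=-\e^{d-2}\sum_e(f_y-f_x)\cdot(v_x\times v_y)+\frac{\e^d}{2d}\sum_e\big(f_x\cdot(v_x\times Av_y)+f_y\cdot(v_y\times Av_x)\big).
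\end{equation}
No monomial contains the same site twice. We may thus substitute operators for $v$ without ambiguity, and \eqref{Heis} says that $\frac i\hbar[H,(f,\sigma)]=\cC_f(\sigma)$. Expanding $\cC_f$ at $m$ and using $\p_tm=b\times m$, we get for time-dependent $f$
\begin{equation}\label{Dfw}
D(f,w)=(f,\rho\times m)+\big(\p_tf+f\times E'(m)+E''(m\times f),\,w\big)+\cQ_f(w).
\end{equation}

Now $\cF=H-E(m)-(f,w)+Kr_\e$ with $f=b+Km$. For this $f$ we have $m\times f=-\p_tm$, whence
$$E''(m\times f)=-\p_tb-\p_t\rho,\qquad f\times E'(m)=f\times\rho-K\p_tm .$$
Moreover $\frac d{dt}E(m)=(\rho,b\times m)=-(f,\rho\times m)$ and $DH=0$. We are left with
\begin{equation}\label{DF}
D\cF=(\p_t\rho-f\times\rho,w)-\cQ_f(w).
\end{equation}
By \eqref{app}, $f$ and its difference quotients are bounded. So $\cQ_f$ is admissible and $\|f\times\rho\|_{-1}\le C\|\rho\|_{-1}$. Lemma \ref{key} gives $\pm D\cF\le C\cM\le2C\cF$, and \eqref{gron} follows from the Gronwall inequality.\qed

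\subsection{Proof of Lemma \ref{key}}

\noindent{\bf Local estimates.} We use three elementary facts.

First, let $X,Y$ be self-adjoint and let $\Pi$ be an orthogonal projector. If $\Pi X\Pi=0$ and $Y$ commutes with $X$ and $\Pi$, then writing $X=(1-\Pi)X+\Pi X(1-\Pi)$ gives
\begin{equation}\label{odd}
|\la\Psi,XY\Psi\ra|\le2\|X\|\,\|(1-\Pi)\Psi\|\,\|Y\Psi\| .
\end{equation}

Second, the kernel of the nonnegative operator $1-\sigma_x\cdot\sigma_y$ is the space of total spin $2s$, on which the exchange of the two spins is the identity. If $\Pi$ projects on this kernel, then $\Pi X\Pi=0$ for every $X$ which is odd under the exchange. Also $1-\Pi\le C(1-\sigma_x\cdot\sigma_y)$, the dimension being finite. Since $R_e\sigma_y$ is unitarily equivalent to $\sigma_y$, the same holds for the pair $(\sigma_x,R_e\sigma_y)$ and the operator $k_e$.

Third, $(\sigma-\omega)|\omega\ra=\zeta\,|\omega\ra'$, where $\zeta\in\C^3$ and $|\omega\ra'$ is the second eigenvector of $\omega\cdot\sigma$. For the north pole, $\zeta=(1,i,0)/\sqrt{2s}$. Since $\zeta\times\zeta=0$,
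\begin{equation}\label{kill}
(\sigma_x-\omega)\times(\sigma_y-\omega)\ |\omega\ra\otimes|\omega\ra=0 .
\end{equation}

Fix a unit vector $\Psi$ and put $\eta_e=\la\e^{-2}k_e+n_x+n_y\ra^{1/2}$, so that $\e^d\sum_e\eta_e^2\le C\la\cG+\cN\ra$. We claim that, for self-adjoint $Y$,
\begin{align}
|\la w_xY\ra|&\le C\la n_x\ra^{1/2}\|Y\Psi\| &&\text{if $Y$ does not act on $x$},\label{a}\\
|\la(w_y-w_x)Y\ra|&\le C\e\,\eta_e\|Y\Psi\| &&\text{if $Y$ acts neither on $x$ nor on $y$},\label{b}\\
|\la w_x\times R_ew_y\ra|&\le C\e\,\eta_e\la n_x+n_y\ra^{1/2}.\label{c}
\end{align}
Let $p_x$ project on $|m_x\ra$ and let $q_x=1-p_x\le s\,n_x$. As $p_xw_xp_x=0$, \eqref{a} is a case of \eqref{odd}. For \eqref{b}, write
$$w_y-w_x=(R_e\sigma_y-\sigma_x)+(1-R_e)w_y .$$
The first term is odd under the exchange of $\sigma_x$ and $R_e\sigma_y$, so \eqref{odd} applies. The second is covered by \eqref{a}. Finally, a component $X$ of $w_x\times R_ew_y=(\sigma_x-m_x)\times(R_e\sigma_y-m_x)$ is odd as well, and $Xp_xp_y=0$ by \eqref{kill}. Thus $X=XY$ with $Y=1-p_xp_y\le q_x+q_y$. This $Y$ commutes with $X$ and with the projector on $\ker k_e$, and \eqref{odd} gives \eqref{c}.

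Taking $Y=1$ in \eqref{a} and \eqref{b} proves \eqref{lin}.

\medskip\noindent{\bf Linear combinations of the $w_x$.} For a real matrix $(\phi_{yx})_{y,x\in\Lambda}$ and a component $w^a$, we have
\begin{equation}\label{sums}
\e^d\sum_y\Big\|\sum_x\phi_{yx}w_x^a\Psi\Big\|^2\le C\|\phi\|^2_{\ell^2\to\ell^2}\la\cN\ra+C\sup_y\sum_x\phi_{yx}^2 .
\end{equation}
Indeed, $w_x^a=w_x^aq_x+\beta_x^*$ with $\beta_x=p_xw_x^aq_x$. Operators at different sites commute, so
$$\Big\|\sum_x\phi_{yx}\beta_x^*\Psi\Big\|^2=\Big\|\sum_x\phi_{yx}\beta_x\Psi\Big\|^2+\sum_x\phi_{yx}^2\la[\beta_x,\beta_x^*]\ra .$$
The vectors $w_x^aq_x\Psi$ and $\beta_x\Psi$ have squared norm at most $C\la n_x\ra$. Applying $\phi$ to these Hilbert space valued sequences gives \eqref{sums}.

\medskip\noindent{\bf Estimate of the pair terms.} In the first part of \eqref{adm} we replace $w_y$ by $R_ew_y$, which changes $\Gamma_e$ by a bounded amount. That part then satisfies \eqref{quad}, by \eqref{c} and the Cauchy--Schwarz inequality. What remains is a bounded number of terms
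$$Z=\e^d\sum_xc_x\,w_x^a\,w^{a'}_{x+\e\be_j},\qquad c_x\in\R,\quad |c_x|\le C .$$
The direct use of \eqref{a} only gives $\la\cN\ra^{1/2}$, which is not enough for a Gronwall argument. We therefore spread the second factor over a large region.

Let $2\le\ell\le\e^{-1}-1$ and take $\pi,\phi_i,U_\ell$ from Lemma \ref{flow} in the appendix. Applying \eqref{flowid} to $F(z)=w^{a'}_{x+\e\be_j+\e z}$, we find
$$Z=\e^d\sum_xc_xw_x^aY_x-\e^d\sum_{i=1}^d\sum_y\big(w^{a'}_{y+\e\be_i}-w_y^{a'}\big)Y_{y,i},$$
$$Y_x=\sum_z\pi(z)\,w^{a'}_{x+\e\be_j+\e z},\qquad Y_{y,i}=\sum_z\phi_i(z)\,(cw^a)_{y-\e\be_j-\e z}.$$
At every site visited by the flow, the $j$-th coordinate exceeds that of $x$ by a number of steps between $1$ and $\ell$. Hence the flow never visits $x$. It follows that $Y_x$ does not act on $x$, and that $Y_{y,i}$ acts neither on $y$ nor on $y+\e\be_i$. By \eqref{sums}, \eqref{flowest} and Young's inequality,
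$$\e^d\sum_x\|Y_x\Psi\|^2+\frac{\e^d}{\ell^2}\sum_{y,i}\|Y_{y,i}\Psi\|^2\le C\Big(\la\cN\ra+\frac{U_\ell}{\ell^2}\Big).$$
Since $\e\ell\le1$, the estimates \eqref{a} and \eqref{b} now give
\begin{equation}\label{Z}
|\la Z\ra|\le C\la\cG+\cN\ra^{1/2}\Big(\la\cN\ra+\frac{U_\ell}{\ell^2}\Big)^{1/2}.
\end{equation}
We have $U_\ell\le C\sum_{n=1}^\ell n^{1-d}$. For $\ell=\e^{-1}-1$ this yields $U_\ell/\ell^2\le Cr_\e$, and \eqref{quad} is proved.\qed

\section{Convergence and fluctuations}\label{secconv}

From now on in this section, $m$ is a smooth solution of \eqref{LL} on $[0,T]\times\T^d$. We set $\cL=-\Delta-A$ and $b=\cL m-B$, and we restrict $m$ and $b$ to $\Lambda$.

\subsection{Proof of Theorem \ref{main}}

By the Taylor formula, $E''u=\cL u+O(\e^2)$ uniformly on $\Lambda$ for smooth $u$. Hence $\rho$ and $\p_t\rho$ are $O(\e^2)$ and \eqref{app} holds. At the initial time,
$$\la\cF\ra_0=\la H\ra_0-E(m_0)-\big(b(0)+Km_0,\la\sigma\ra_0-m_0\big)+Kr_\e\le C(\alpha+r_\e).$$
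Then \eqref{conv} follows from \eqref{gron} and \eqref{lin}.\qed

\subsection{Validity of spin-wave theory}

The linearization of \eqref{LL} at $m$ is
\begin{equation}\label{linLL}
\p_tv=b\times v+\cL v\times m,\qquad v\cdot m=0 .
\end{equation}
Let $\nabla_t,\nabla_j$ be the derivatives followed by the projection on $m^\perp$. Then \eqref{linLL} reads $\nabla_tv=m\times\sum_j\nabla_j^2v+Vv$, with $V$ smooth and of order zero. The map $m\times\cdot$ is skew and commutes with these derivatives. So \eqref{linLL} is a linear Schr\"odinger equation on a Hermitian line bundle, and it is well-posed in $C^\infty$ in both directions of time.

For smooth $g:\T^d\to\R^3$, the fluctuation field is
$$\Phi_t(g)=\hbar^{-1/2}\big(g,\sigma-m(t)\big).$$
As in Hepp's work \cite{Hepp}, we describe it through the unitary operators $e^{i\Phi_t(g)}$.

\begin{theo}\label{fluct}
Let $\Psi(0)=\Psi_{m_0}$ and $t\in[0,T]$. Let $v$ solve \eqref{linLL} with $v(t)=g\times m(t)$, and put $g_0=m_0\times v(0)+(g\cdot m(t))\,m_0$. Then, with $C$ independent of $\e$,
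\begin{align}
\big|(g,\la\sigma\ra_t-m(t))\big|&\le Cr_\e,\label{weak}\\
\Big|\big\la e^{i\Phi_t(g)}\big\ra_t-\exp\Big(-\frac14\int_{\T^d}|v(0)|^2\Big)\Big|&\le Cr_\e\e^{-d/2},\label{clt}\\
\big\|e^{i\Phi_t(g)}\Psi(t)-e^{-itH/\hbar}e^{i\Phi_0(g_0)}\Psi(0)\big\|^2&\le Cr_\e\e^{-d/2}.\label{weyl}
\end{align}
In particular, if $d\le3$, the law of $\Phi_t(g)$ in the state $\Psi(t)$ converges to the centred Gaussian law of variance $\frac12\int|v(0)|^2$.
\end{theo}

For $d\geq3$, the error in \eqref{weak} has the same order as the consistency error of the lattice Laplacian.

\subsection*{Proof of Theorem \ref{fluct}}

For $0\le\tau\le t$, let $f(\tau)=m(\tau)\times v(\tau)+\lambda m(\tau)$, where $\lambda=g\cdot m(t)$ does not depend on $\tau$. Then $f(t)=g$, $f(0)=g_0$ and $m\times f=-v$. From \eqref{linLL} we obtain
$$\p_\tau f+f\times b+\cL(m\times f)=-(m\cdot\cL v)\,m .$$
Consequently \eqref{Dfw} becomes
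$$D(f,w)=\e^d\sum_x(m\cdot\cL v)(x)\,n_x+\cQ_f(w)+O(\e^2),$$
where the remainder is measured in operator norm. By Lemma \ref{key},
\begin{equation}\label{DPhi}
\pm D(f,w)\le C\cM .
\end{equation}
Since $\la\cM\ra_\tau\le Cr_\e$ by \eqref{gron} and $\la w\ra_0=0$, this proves \eqref{weak}.

Write $\Phi=\Phi_\tau(f(\tau))=s\hbar^{1/2}\sum_xf_x\cdot w_x$. The operator $k_e$ commutes with $f_x\cdot(\sigma_x+R_e\sigma_y)$, and $f_y-R_e^Tf_x=O(\e)$. Hence
$$\|[k_e^{1/2},\Phi]\|\le C\e\hbar^{1/2},\qquad \|[n_x^{1/2},\Phi]\|\le C\hbar^{1/2}.$$
The same bounds hold for the commutators with $e^{i\theta\Phi}$, $|\theta|\le1$. As $\hbar\le Cr_\e$, we get
\begin{equation}\label{conj}
e^{-i\theta\Phi}\cM e^{i\theta\Phi}\le2\cM+C\hbar\le C\cM .
\end{equation}

Let $\Psi'$ be a second normalized solution of \eqref{S}, in which the initial expectation of $\cM$ is $O(r_\e)$. Since $D$ is a derivation,
$$De^{i\Phi}=i\int_0^1e^{i\theta\Phi}(D\Phi)\,e^{i(1-\theta)\Phi}\,d\theta .$$
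Using \eqref{DPhi}, \eqref{conj} and \eqref{gron}, we find
$$\Big|\frac d{d\tau}\la\Psi',e^{i\Phi}\Psi\ra\Big|\le C\hbar^{-1/2}\|\cM^{1/2}\Psi'\|\,\|\cM^{1/2}\Psi\|\le Cr_\e\e^{-d/2}.$$
By \eqref{conj} we may take $\Psi'(0)=e^{i\Phi_0(g_0)}\Psi(0)$. The scalar product then starts from $1$, which gives \eqref{weyl}.

The choice $\Psi'=\Psi$ reduces \eqref{clt} to the computation of $\la e^{i\Phi_0(g_0)}\ra_0$. In the product state, $\Phi_0(g_0)$ is a sum of $\e^{-d}$ independent centred variables of size $O(\e^{d/2})$, with variances $\frac12\e^d|v(0,x)|^2$. Thus $\la e^{i\Phi_0(g_0)}\ra_0=\exp(-\frac14\int|v(0)|^2)+O(\e^{d/2})$, and \eqref{clt} follows. For $d\le3$ we have $r_\e\e^{-d/2}\to0$. Applying \eqref{clt} to the multiples of $g$ gives the convergence in law.\qed

\section{Weak solutions for arbitrary times}\label{secglobal}

We now drop every smoothness assumption. Let $\mathcal X$ be the set of $v\in L^2(\T^d,\R^3)$ with $|v|\le1$. It is compact for the weak topology. We say that a bounded sequence of vectors $\Psi^\e$ has the \emph{limit measure} $\mu$ on $\mathcal X$ if
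\begin{equation}\label{limit}
\big\la\Psi^\e,(g_1,\sigma)\cdots(g_k,\sigma)\Psi^\e\big\ra\longrightarrow\int_{\mathcal X}\prod_{i=1}^k\Big(\int g_i\cdot v\Big)\,d\mu(v)
\end{equation}
for all $k\geq0$ and all continuous $g_i$. For $v\in\mathcal X\cap H^1$, set
$$C_g(v)=\int_{\T^d}\Big(-\sum_j\p_jg\cdot(v\times\p_jv)+g\cdot\big(v\times(Av+B)\big)\Big).$$
A \emph{weak solution} of \eqref{LL} is a path $m\in C([0,T],\mathcal X)\cap L^2(0,T;H^1)$ with $|m|=1$ almost everywhere and $\frac d{dt}\int g\cdot m=C_g(m)$ for every smooth $g$.

\begin{theo}\label{global}
Let $d$, $s$ and $T$ be arbitrary, and let $\Psi^\e$ be normalized solutions of \eqref{S} with $\la H\ra_0\to E_0\in\R$. There exist a subsequence and a probability measure on the weak solutions of \eqref{LL} such that, for every $t\in[0,T]$, the law of $m(t)$ is the limit measure of $\Psi^\e(t)$. The expectation of $\cE(m(t))$ is at most $E_0$.

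If in addition $\|(H-E_0)\Psi^\e(0)\|\to0$, then almost surely $m(t)\in H^1(\T^d,\mathbb S^2)$ and $\cE(m(t))\le E_0$ for all $t$.
\end{theo}

We do not claim that this measure is unique. The passage through a Liouville equation follows the approach of Ammari and Nier \cite{AN} to mean-field limits. The step specific to our problem is the identification of the spin current, which is the content of the next lemma. We write $h_{xy}=1-\sigma_x\cdot\sigma_y$ for $x\neq y$, $h_{xx}=0$ and $H_0=\e^{d-2}\sum_eh_{xy}$. Note that $\|H-H_0\|\le C$.

\begin{lem}\label{static}
Let $\Psi^\e$ be a bounded sequence with limit measure $\mu$, and suppose that $\la H_0\ra=\la\Psi^\e,H_0\Psi^\e\ra$ is bounded. Then $\mu$ is carried by $H^1(\T^d,\mathbb S^2)$ and, for smooth $g$,
$$\int\cE\,d\mu\le\liminf\la H\ra,\qquad \la\cC_g(\sigma)\ra\to\int C_g\,d\mu .$$
\end{lem}

\subsection{Proof of Lemma \ref{static}}

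By uniform approximation with sums of products, \eqref{limit} also gives the limit of double sums $\e^{2d}\sum_{x,y}\la\sigma_x\cdot J^\e(x,y)\sigma_y\ra$ whose kernels converge uniformly to a continuous kernel.

\medskip\noindent{\bf Regularity of the limit.} We use the octopus inequality of Caputo, Liggett and Richthammer \cite{CLR}. It states that in any unitary representation of the symmetric group, for positive weights $c_i$, the transpositions satisfy
$$\sum_{i\geq1}c_i(1-T_{0i})\geq\sum_{1\le i<j}\frac{c_ic_j}{\sum_lc_l}\,(1-T_{ij}).$$
Its use to move particles over long distances comes from \cite{Chen}. Realize each spin as the symmetric part of $2s$ spins $\frac12$. Then $2s^2h_{xy}=\sum_{i,j}(1-T_{x_iy_j})$. For distinct sites $x,y,z$, apply the inequality with centre $y_j$, weights $\theta$ at the $x_i$ and weights $1-\theta$ at the $z_i$. Summing over $j$, we obtain
$$\theta h_{xy}+(1-\theta)h_{yz}\geq\theta(1-\theta)h_{xz},\qquad 0<\theta<1 .$$
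Optimizing in $\theta$ shows that $\dd(x,y)=\la h_{xy}\ra^{1/2}$ satisfies the triangle inequality. Hence, for $z\in\e\Z^d$,
\begin{equation}\label{shift}
\e^d\sum_x\dd(x,x+z)^2\le\Big(\sum_j|z_j|\,a_j\Big)^2,\qquad a_j^2=\e^{d-2}\sum_x\la h_{x,x+\e\be_j}\ra .
\end{equation}
Take a subsequence along which $a_j\to\bar a_j$ and $\sum_j\bar a_j^2=\liminf\la H_0\ra$. We average \eqref{shift} against continuous nonnegative functions of $z$ and pass to the limit. This gives
$$\int\Big(1-\int v(x)\cdot v(x+z)\,dx\Big)d\mu(v)\le\Big(\sum_j|z_j|\,\bar a_j\Big)^2$$
for every $z$, both sides being continuous in $z$. At $z=0$ we find that $|v|=1$ for $\mu$-almost every $v$. The integrand is then $\frac12\|v(\cdot+z)-v\|_{L^2}^2$. Letting $z\to0$ along each axis, Fatou's lemma yields
\begin{equation}\label{lsc}
\frac12\int\|\nabla v\|_{L^2}^2\,d\mu\le\liminf\la H_0\ra .
\end{equation}

\noindent{\bf Nearest-neighbour terms.} For distinct sites $x,y,z$, we claim that
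\begin{align}
|\la\sigma_x^a\sigma_y^{a'}-\sigma_x^a\sigma_z^{a'}\ra|&\le C\,\dd(y,z),\label{rep1}\\
|\la\sigma_x\times\sigma_y-\sigma_z\times(\sigma_y-\sigma_x)\ra|&\le C\,\dd(x,y)\big(\dd(x,y)+\dd(x,z)\big).\label{rep2}
\end{align}
The first bound is \eqref{odd} applied to the odd operator $\sigma_y^{a'}-\sigma_z^{a'}$. The operator in the second one is
$$X=\sigma_x\times\sigma_y+\sigma_y\times\sigma_z+\sigma_z\times\sigma_x .$$
It is unchanged when the same vector $\omega$ is subtracted from the three spins. By \eqref{kill}, it annihilates all the vectors $|\omega\ra^{\otimes3}$, which span the space of total spin $3s$. That space equals $\ker(h_{xy}+h_{xz})$: a vector in this kernel is symmetric in $x,y$, so it is annihilated by $h_{yz}$ too. Let $Y$ project on the orthogonal complement. Then $X=XY$ and $Y\le C(h_{xy}+h_{xz})$, and $Y$ commutes with $X$ and $h_{xy}$. Since $X$ is odd under the exchange of $x$ and $y$, \eqref{odd} gives \eqref{rep2}.

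Let $\chi_\delta$ be a smooth probability density supported in $\{\delta/2<|z|<\delta\}$. Let $\sigma^\delta_x$ be the average of the $\sigma_{x+z}$ with weights proportional to $\chi_\delta(z)$, and define $v^\delta$ in the same way. For smooth $\varphi$ and small $\e$, \eqref{rep2} and \eqref{shift} give
$$\e^{d-1}\sum_x\varphi(x)\cdot\la\sigma_x\times\sigma_{x+\e\be_j}\ra=\e^d\sum_x\varphi(x)\cdot\Big\la\sigma_x^\delta\times\frac{\sigma_{x+\e\be_j}-\sigma_x}\e\Big\ra+O(\delta).$$
After a summation by parts, the right-hand sum is a double sum with a uniformly convergent kernel. It therefore tends to $\iint\varphi\cdot(v^\delta\times\p_jv)\,dx\,d\mu$. Letting $\delta\to0$ with the help of \eqref{lsc}, we conclude that the left-hand side tends to $\iint\varphi\cdot(v\times\p_jv)\,dx\,d\mu$.

By \eqref{odd} we also have
\begin{equation}\label{cur}
|\la\sigma_x\times\sigma_y\ra|\le C\,\dd(x,y)\,\|\Psi^\e\| ,
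\end{equation}
so the limit is unchanged when $\varphi=\p_jg$ is replaced by the difference quotient which occurs in \eqref{Qf}. In the same way, \eqref{rep1} shows that $\e^d\sum_x\varphi(x)\la\sigma_x^a\sigma^{a'}_{x+\e\be_j}\ra\to\iint\varphi\,v^av^{a'}dx\,d\mu$ for scalar $\varphi$. This identifies the limits of $\la\cC_g(\sigma)\ra$ and of $\la H-H_0\ra$. Together with \eqref{lsc}, it proves the lemma.\qed

\subsection{Proof of Theorem \ref{global}}

Let $(g_i)$ be an orthonormal basis of real trigonometric vector fields and let $X_i=(g_i,\sigma)$. For an edge $(x,y)$, the operator $h_{xy}$ commutes with $\sigma_x+\sigma_y$, so that $\|[h_{xy}^{1/2},X_i]\|\le C_i\e^{d+1}$. By conservation of energy, $\|H_0^{1/2}P\Psi^\e(t)\|$ is thus bounded, uniformly in $\e$ and $t$, for every polynomial $P$ in the $X_i$. Moreover $\pm\cC_g(\sigma)\le C(H_0+1)$ by \eqref{cur}. Hence the right-hand side of
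\begin{equation}\label{mom}
\frac d{dt}\la X_{i_1}\cdots X_{i_k}\ra_t=\sum_{l=1}^k\big\la X_{i_1}\cdots X_{i_{l-1}}\,\cC_{g_{i_l}}(\sigma)\,X_{i_{l+1}}\cdots X_{i_k}\big\ra_t
\end{equation}
is bounded. Along a subsequence, all moments converge uniformly on $[0,T]$.

Each $X_i$ is bounded and $\|[X_i,X_j]\|=O(\hbar)$. By the GNS construction, the limiting moments are those of commuting bounded self-adjoint operators. They are therefore the moments of a probability measure $\mu_t$ on a product of compact intervals. For a trigonometric polynomial $g=\sum c_ig_i$ we have $\|(g,\sigma)\|\le\|g\|_{L^1}+o(1)$. So every point $\xi$ of the support satisfies $|\sum c_i\xi_i|\le\|g\|_{L^1}$, which means that $\xi_i=\int g_i\cdot v$ for some $v\in\mathcal X$. Thus $\mu_t$ is the limit measure of $\Psi^\e(t)$.

For a complex polynomial $P$, the sequence $P\Psi^\e(t)$ has the limit measure $|P|^2\mu_t$ and satisfies the assumptions of Lemma \ref{static}. By polarization we can pass to the limit in every term of \eqref{mom}. Dominated convergence in time gives
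\begin{equation}\label{liou}
\frac d{dt}\int F\,d\mu_t=\sum_i\int C_{g_i}\,\p_iF\,d\mu_t
\end{equation}
for polynomials $F(\xi)$. By density, this holds for all $C^1$ functions of finitely many coordinates. Lemma \ref{static} also gives $\int\cE\,d\mu_t\le E_0$, so that $\int_0^T\!\int|C_{g_i}|\,d\mu_t\,dt<\infty$.

We now use the superposition principle in $\R^\N$ \cite[Theorem 7.1]{AT}. It concerns a weakly continuous family of probability measures solving a continuity equation such as \eqref{liou}, for a Borel vector field each of whose components is integrable for $d\mu_t\,dt$. It states that the $\mu_t$ are the time marginals of a probability measure on continuous integral curves of the field. In our case, almost every curve lies in the closed set $\mathcal X$ at rational times, hence at all times. By Fubini's theorem it belongs to $L^2(0,T;H^1)$ and has modulus one. It is thus a weak solution.

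For the last assertion, note that $\|(H-E_0)\Psi^\e(t)\|$ is conserved. The bounds used for \eqref{mom} give $\la P\Psi^\e,[H,P]\Psi^\e\ra=O(\hbar)$. Hence $\la P\Psi^\e,(H-E_0)P\Psi^\e\ra\to0$, and Lemma \ref{static} yields $\int|P|^2(\cE-E_0)\,d\mu_t\le0$. Polynomials are dense in $C(\mathcal X)$, so $\mu_t$ is carried by $\{v\in H^1(\T^d,\mathbb S^2):\cE(v)\le E_0\}$. This set is closed in $\mathcal X$, and we conclude by using rational times again.\qed

\section{The Landau--Lifshitz limit in a bounded sample}\label{secsample}

Let $\Omega\subset\R^3$ be a smooth bounded domain and let $B$ be smooth on $\R^3$. With $Q_x=x+\e(-\frac12,\frac12)^3$, we now take
$$\Lambda=\{x\in\e\Z^3:\ Q_x\cap\Omega\neq\emptyset\}$$
and keep the edges with both ends in $\Lambda$. No boundary condition is imposed on the spins. We add to \eqref{H}, and correspondingly to $E$, the dipolar energy
$$-\frac\gamma2\,\e^6\sum_{x\neq y}\sigma_x\cdot W(x-y)\sigma_y,\qquad W(z)=\frac{3z\otimes z-|z|^2}{4\pi|z|^5},\qquad\gamma\geq0 .$$
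The stray field of $m$ in $\Omega$ is
$$h[m]=\nabla\,{\rm div}\Big(\frac1{4\pi|\cdot|}*m1_\Omega\Big)={\rm p.v.}\,W*(m1_\Omega)-\frac m3 .$$
By classical potential theory, it is smooth on $\overline\Omega$ when $m$ is. The limit problem is
\begin{equation}\label{LLO}
\p_tm=m\times\big(\Delta m+Am+B+\gamma h[m]\big)\ \text{ in }\Omega,\qquad \p_\nu m=0\ \text{ on }\p\Omega .
\end{equation}
To restrict a function to $\Lambda$, we evaluate it at fixed points $\bar x\in Q_x\cap\Omega$, with $\bar x=x$ if $x\in\Omega$.

\begin{theo}\label{sample}
Let $m:[0,T]\times\overline\Omega\to\mathbb S^2$ be a smooth solution of \eqref{LLO}. For every $s$ and all small $\e$, the estimate \eqref{conv} holds with $r_\e=\e^{1/2}$.
\end{theo}

We have not tried to optimize the exponent.

\subsection*{Proof of Theorem \ref{sample}}

Set $r_\e=\e^{1/2}$ and $b=-(\Delta m+Am+B+\gamma h[m]+\frac\gamma3m)$. The first two conditions in \eqref{app} hold. The dipolar energy only couples distinct sites, so \eqref{Fexp} and \eqref{DF} remain true. The forms $\cQ_*$ and $\cQ_f$ now contain in addition a bounded number of terms
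\begin{equation}\label{Zdip}
Z'=\e^3\sum_xc_x\,w_x^a\sum_{z\in\Z^3\setminus\{0\}}W_0(z)\,w^{a'}_{x+\e z}.
\end{equation}
Here $W_0$ is an entry of $W$, $c$ is real and bounded, and $w=0$ outside $\Lambda$. The estimates \eqref{a}--\eqref{sums}, and hence \eqref{lin}, did not use periodicity. It therefore suffices to prove \eqref{quad} for $Z$ and $Z'$, and to check the last condition in \eqref{app}. The proofs of Theorems \ref{stab} and \ref{main} then apply unchanged.

We shall use two facts. For $\delta\geq\e$, there are $O(\delta\e^{-3})$ sites within distance $\delta$ of $\p\Omega$. Also, the sum of $W$ over the lattice points of any sphere centred at $0$ vanishes. Indeed, this sum is a multiple of the identity by cubic symmetry, and it is traceless.

\medskip\noindent{\bf Estimate for $Z$.} Take $\ell=\lceil\e^{-1/4}\rceil$. The sites within $2\ell\e$ of $\p\Omega$ contribute $O(\ell\e)=O(r_\e)$. For the other sites the flow stays in $\Lambda$, so \eqref{Z} holds, with $U_\ell/\ell^2\le Cr_\e$.

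\medskip\noindent{\bf Estimate for $Z'$.} We split \eqref{Zdip} at $|z|=L=\e^{-1/6}$. Convolution with $W_01_{|z|>L}$ is bounded on $L^2(\R^3)$ uniformly in $L$, because $W_0$ is smooth, homogeneous of degree $-3$ and has zero spherical mean \cite[Chapter II]{Stein}. Testing on functions which are constant on unit cubes gives a bounded convolution on $\ell^2(\Z^3)$. Its kernel differs from $W_01_{|z|>L}$ by $O(L^{-3})$ on the shell $||z|-L|\le2$ and by $O(|z|^{-4})$ elsewhere. The difference is bounded in $\ell^1$, so convolution with $W_01_{|z|>L}$ is uniformly bounded on $\ell^2(\Z^3)$. By \eqref{a} and \eqref{sums}, the part $|z|>L$ contributes at most
$$C\la\cN\ra^{1/2}\big(\la\cN\ra+L^{-3}\big)^{1/2},\qquad L^{-3}=r_\e .$$

In the part $|z|\le L$, the sites within $2L\e$ of $\p\Omega$ contribute $O(\e L\log L)=O(r_\e)$. At the other sites, the cancellation of $W$ allows us to replace $w^{a'}_{x+\e z}$ by $w^{a'}_{x+\e z}-w^{a'}_{x+\e\be_1}$. We telescope this difference along a simple path in the punctured cube $\{0<|z|_\infty\le L\}$, and apply \eqref{b} with $Y=w_x^a$. Each edge lies in $O(L^3)$ of these cubes, so the total is at most
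$$C\e L^3\log L\ \e^3\sum_e\eta_e\le C\e^{1/2}|\log\e|\,\la\cM\ra^{1/2}\le Cr_\e^{1/2}\la\cM\ra^{1/2}.$$
This proves \eqref{quad} for $Z'$.

\medskip\noindent{\bf Consistency of the exchange term.} Let $u$ be $m$ or $\p_tm$, so that $\p_\nu u=0$. For $e=(x,x+\e\be_j)$, let $\Sigma_e$ be the face between the two cubes and let $F_e=\e^{-2}\int_{\Sigma_e\cap\Omega}\p_ju$. The divergence theorem in the sets $Q_x\cap\Omega$ gives, for every $v:\Lambda\to\R^3$,
$$\e^3\sum_eF_e\cdot\frac{v_y-v_x}\e=-\sum_xv_x\cdot\int_{Q_x\cap\Omega}\Delta u .$$
We have $F_e=(u_y-u_x)/\e+O(\e)$ and $\e^{-3}\int_{Q_x\cap\Omega}\Delta u=\Delta u(\bar x)+O(\e)$, except at $O(\e^{-2})$ edges and sites, where the errors are $O(1)$. So the lattice Laplacian of $u$ differs from $\Delta u$ by $O(\e^{1/2})$ in the norm $\|\cdot\|_{-1}$. By the same count, the errors in the terms with $A$ and $B$ are $O(\e^{1/2})$ in the norm $\|\cdot\|$.

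\medskip\noindent{\bf Consistency of the dipolar term.} We compare $\e^3\sum_{y\neq x}W(x-y)u_y$ with ${\rm p.v.}\,W*(u1_\Omega)(\bar x)$. Let $\delta=\e^{2/3}$. At sites within $2\delta$ of $\p\Omega$, the difference is $O(|\log\e|)$.

At any other site, let $\chi$ be a radial cutoff at scale $\delta$, equal to $1$ for $|z|\le\delta/2$ and to $0$ for $|z|\geq\delta$. Replacing $u(y)$ by $u(y)-\chi(y-x)u(x)$ changes neither the sum nor the integral. With $z=y-x$, the new integrand is $O(|z|^{-2})$ with gradient $O(|z|^{-3})$ for $|z|\le\delta/2$. Elsewhere in $\Omega$ it is $O(|z|^{-3})$ with gradient $O(|z|^{-4})$. The cubes contained in $\Omega$ thus produce an error $O(\e|\log\e|+\e/\delta)$. Those which meet $\p\Omega$ produce at most $C\e\int_{\p\Omega}|x-y|^{-3}dy\le C\e/\delta$.

The squared norm $\|\cdot\|^2$ of the difference is therefore $O(\delta|\log\e|^2+\e^2/\delta^2)=O(r_\e)$. Altogether $\|\rho\|_{-1}^2+\|\p_t\rho\|_{-1}^2\le Cr_\e$, as required.\qed

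\appendix
\section{A lemma about flows on the lattice}

The proof of Lemma \ref{key} used the following variant of the flow lemma of \cite{JM}. We build the flow from P\'olya's urn, as in \cite{LP}. For $z\in\N^d$, write $|z|_1=z_1+\dots+z_d$. Let $u_n=\binom{n+d-1}{d-1}^{-1}$ be the inverse of the number of points with $|z|_1=n$, and let $U_\ell=\sum_{n=0}^{\ell-1}u_n$.

\begin{lem}\label{flow}
For every integer $\ell\geq2$ there are nonnegative functions $\pi$ and $\phi_1,\dots,\phi_d$ on $\N^d$, supported in $\{|z|_1\le\ell-1\}$ and $\{|z|_1\le\ell-2\}$ respectively, such that every function $F$ on $\N^d$ satisfies
\begin{equation}\label{flowid}
F(0)=\sum_z\pi(z)F(z)-\sum_{z,i}\phi_i(z)\big(F(z+\be_i)-F(z)\big),
\end{equation}
and
\begin{equation}\label{flowest}
\sum_z\pi=1,\qquad\sum_z\pi^2=\frac{U_\ell}{\ell^2},\qquad\sum_{z,i}\phi_i\le\ell,\qquad\sum_{z,i}\phi_i^2\le U_\ell .
\end{equation}
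\end{lem}

\noindent{\it Proof.} For $n=|z|_1\le\ell-1$, set
$$\pi(z)=\frac{u_n}\ell,\qquad \phi_i(z)=\Big(1-\frac{n+1}\ell\Big)u_n\,\frac{z_i+1}{n+d}.$$
The flow leaving $z$ is $\sum_i\phi_i(z)=(1-\frac{n+1}\ell)u_n$. For $1\le n\le\ell-1$, the flow entering $z$ is
$$\sum_{i:\,z_i\geq1}\phi_i(z-\be_i)=\Big(1-\frac n\ell\Big)u_{n-1}\frac n{n+d-1}=\Big(1-\frac n\ell\Big)u_n .$$
Hence the coefficient of $F(z)$ on the right of \eqref{flowid} is $1$ for $z=0$ and $0$ otherwise. Since $\sum_i\phi_i(z)\le u_n$ and level $n$ contains $1/u_n$ points, \eqref{flowest} follows by summing over the levels.\qed

\end{document}
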